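\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\divop}{div}
\DeclareMathOperator{\iRe}{Re}
\DeclareMathOperator{\iIm}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ul}{u_{\mathrm{lin}}}
\allowdisplaybreaks

\begin{document}

\title[Blow-up criteria below scaling without symmetry]{Blow-up criteria below scaling for defocusing energy-supercritical NLS without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a blow-up criterion below scaling for the defocusing energy-supercritical nonlinear Schr\"odinger equation with general data. It holds for every energy-supercritical power in three dimensions, and for the quintic and all higher algebraic powers in every dimension $d\ge4$. The admissible distance below the critical regularity is polynomially small in the a priori bound. Known self-similar blow-up solutions show that this cannot be improved in general, apart from the exponent.

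The same argument shows that a bound $E\geq2$ on the critical Sobolev norm implies scattering, with Strichartz norm at most $\exp(E^C)$. This includes the non-radial energy-critical equation on $\R^3$. We also obtain logarithmic lower bounds for the critical norm at a blow-up time.
\end{abstract}

\maketitle

\section{Introduction}

We study the defocusing nonlinear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u):=|u|^pu,\qquad u(0)=u_0\in\dot H^{s_c}(\R^d),
\end{equation}
where $\alpha=2/p$ and $s_c=d/2-\alpha$. Throughout the paper,
\[
d\ge3,\qquad p\ge4,\qquad\text{and $p$ is an even integer or }p>k:=\lfloor d/2\rfloor+2 .
\]
Thus $s_c\ge1$. For $d\le5$ every real $p\geq4$ is allowed, and for $d=3$ this is the whole energy-critical and energy-supercritical range. The scaling $u\mapsto\lambda^\alpha u(\lambda^2t,\lambda x)$ preserves the equation, the $\dot H^{s_c}$ norm, and the scattering norm
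\[
\|u\|_{S}=\|u\|_{L^{p(d+2)/2}_{t,x}([0,T_+)\times\R^d)} .
\]
Here $[0,T_+)$ is the maximal forward interval of existence. Negative times are covered by time reversal.

For $s_c>1$ the conserved mass and energy do not control the critical norm, and one asks whether an a priori bound in $\dot H^{s_c}$ implies scattering. Concentration compactness has given positive answers for $d\ge5$ (Killip--Visan \cite{KV}, Li--Li \cite{LL}; see \cite[\S1.1]{BCGS} for later extensions), and for $d=4$, $2<p\le4$ \cite{MMZ,DMMZ}. For $d=3$, and for $d=4$ with $p>4$, the results known to us assume radial symmetry (Murphy \cite{Mu}, Lu--Zheng \cite{LZ}). These theorems give no explicit bounds.

Blow-up does occur. It was first constructed by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}, in dimensions $d\ge5$. Recently Buck, Carballeira, G\'omez-Serrano and Shi \cite{BCGS} found asymptotically self-similar blow-up for $(d,p)=(3,26),(4,8),(5,6)$ in our notation. See also \cite{OA} for the torus $\mathbb T^{12}$.

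Our starting point is a theorem of Bulut \cite{Bu}, motivated in part by \cite{CH}. For radial solutions with $(d,p)=(3,6)$ and data of size $M$ in $\dot H^{s_c}\cap\dot H^{s_c+1}$, she proved that a bound $E$ in $\dot H^{s_c-\delta}$ implies scattering when $\delta<\delta_0(E,M)$. Her proof gives a threshold $\delta_0$ that is exponentially small in a power of $E$. Our main result removes the symmetry assumption, covers all the pairs $(d,p)$ above, and makes the threshold polynomial.

\begin{theorem}\label{thm1}
Let $s_c>1$. There is $C=C(d,p)$ with the following property. Let $u$ solve \eqref{nls} with $u_0\in\dot H^{s_c}\cap\dot H^{s_c+1}$, and suppose that
\[
\|u_0\|_{\dot H^{s_c+1}}\le M,\qquad \sup_{0\le t<T_+}\|u(t)\|_{\dot H^{s_c-\delta}}\le E .
\]
Put $\cE=2+EM^\delta$. If $0<\delta\le\cE^{-C}$, then $T_+=\infty$, $u$ scatters, and
\[
\|u\|_S\le\exp(\cE^C),\qquad \|u\|_{L^\infty_{t,x}}\le\exp(\cE^C)M^\alpha .
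\]
\end{theorem}

In particular, for $M\ge2$ one may take $\delta_0=\min\{(2+2E)^{-C},1/\log_2M\}$. At $\delta=0$ no extra regularity is needed. Write $\ul(t)=e^{it\Delta}u_0$ for $t\in\R$, and
\[
\cA(t)=\sup_{\tau>0}\Big(\frac1\tau\int_{t-\tau}^t\|\ul(t')\|_{L^\infty}^2\,dt'\Big)^{1/2}.
\]

\begin{theorem}\label{thm2}
Let $s_c\ge1$ and $E\ge2$. If $\sup_{0\le t<T_+}\|u(t)\|_{\dot H^{s_c}}\le E$, then $T_+=\infty$, $u$ scatters, and with $C=C(d,p)$,
\[
\|u\|_S\le\exp(E^C),\qquad \|u(t)\|_{L^\infty}\le\exp(E^C)\,\cA(t)\quad(t\ge0).
\]
\end{theorem}

To our knowledge even the qualitative conclusion is new for $d=3$, $p>4$ and for $d=4$, $p>4$. For $(d,p)=(3,4)$ the hypothesis follows from conservation of energy. We therefore recover the theorem of Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}, whose proof gives a bound larger than any fixed tower of exponentials. Single exponential bounds were known for radial data, by Tao \cite{T} in the energy-critical case and by Bulut \cite{Bu} for $(3,6)$.

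Both theorems follow from a regularity criterion involving a single frequency scale. With $P_{\le N},P_N,P_{>N}$ the Littlewood--Paley projections, set
\[
\|f\|_{\dot B^\nu}=\sup_{N>0}N^\nu\|P_Nf\|_{L^2},\qquad
\|f\|_{X^\sigma}=\sup_{N>0}N^{\sigma-1}\|\nabla P_{>N}f\|_{L^2}\quad(\sigma\ge1).
\]
Thus $\dot B^\nu=\dot B^\nu_{2,\infty}$, and $\|f\|_{\dot B^\sigma}\lesssim\|f\|_{X^\sigma}\le\|f\|_{\dot H^\sigma}$. For $\sigma>1$ the norms of $X^\sigma$ and $\dot B^\sigma$ are equivalent.

\begin{proposition}\label{prop}
There are $C_0,\delta_*>0$, depending only on $d$ and $p$, with the following property. Let $0\le\delta\le\delta_*$ and $\sigma=s_c-\delta\ge1$. Let $u$ solve \eqref{nls} on $[0,t]$, and let $N>0$ and $B\ge2$ satisfy
\[
N^\delta\sup_{0\le t'\le t}\|u(t')\|_{X^\sigma}\le B.
\]
If, for some $t_*\in[0,t]$ with $t-t_*\le N^{-2}$,
\[
\|P_{\le N}u(t_*)\|_{L^\infty}+\cA(t)\le B^{-C_0}N^\alpha,
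\]
then $\|u(t)\|_{L^\infty}\le N^\alpha$.
\end{proposition}

A singularity must therefore be visible at every scale above its own. Counting these scales gives rates of growth.

\begin{corollary}\label{cor}
Let $s_c>1$, $u_0\in\dot H^{s_c}\cap\dot H^{s_c+1}$ and $T_+<\infty$. There are $c,C>0$, depending only on $d$ and $p$, such that the following hold.
\begin{enumerate}
\item[(a)] For $t$ near $T_+$, $\ \sup_{0\le t'\le t}\|u(t')\|_{\dot H^{s_c}}\ge|\log(T_+-t)|^c$.
\item[(b)] If $B=2+\sup_{0\le t<T_+}\|u(t)\|_{\dot B^{s_c}}$ is finite, then for $t$ near $T_+$ and for all sufficiently small $\delta>0$,
\[
\|u(t)\|_{\dot H^{s_c}}\ge B^{-C}|\log(T_+-t)|^{1/2},\qquad
\liminf_{t\nearrow T_+}\|u(t)\|_{\dot H^{s_c-\delta}}\ge B^{-C}\delta^{-1/2}.
\]
\end{enumerate}
\end{corollary}

\begin{proposition}\label{sharp}
For $(d,p)\in\{(3,26),(4,8),(5,6)\}$, the blow-up solutions of \cite{BCGS} are bounded in $\dot B^{s_c}$. With constants depending on the solution, they satisfy
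\[
\sup_{0\le t<T_+}\|u(t)\|_{\dot H^{s_c-\delta}}\lesssim\delta^{-1/2}\quad(0<\delta\le1),\qquad
\|u(t)\|_{\dot H^{s_c}}\lesssim1+|\log(T_+-t)|^{1/2}.
\]
\end{proposition}

For these pairs, then, no $\delta>0$ works for all $E$. More precisely, Theorem \ref{thm1} is false if $\delta\le\cE^{-C}$ is replaced by $\delta\le\cE^{-a}$ with $a<2$. Both rates in Corollary \ref{cor}(b) are attained. We do not determine the best exponent in Theorem \ref{thm1} or in Corollary \ref{cor}(a). Nor do we decide whether a fixed $\delta$ works for other pairs, such as $(3,6)$.

We now describe the proof of Proposition \ref{prop}. On a time interval ending at $t$, we subtract from $u$ the small solution issued from its low frequencies. The remainder has finite mass and obeys an interaction Morawetz estimate. That estimate makes the nonlinearity a weak source, so the wave it emits is smaller, by a power, than the wave we subtracted. We may then repeat the argument at twice the frequency on a shorter interval, and the emitted waves are summable.

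The interaction Morawetz estimate comes from \cite{CKSTT04}, and its use on high frequencies from \cite{CKSTT}. Bounds for the nonlinearity in $L^2_tL^1_x$ appear in \cite{CKSTT}, and Su and Zhao \cite{SZ} close such a bound together with a Morawetz estimate for a minimal counterexample. The splitting into a smooth solution and a remainder is in the spirit of Bourgain \cite{B98}. Local conservation of mass, dispersion of the distant past, and the counting of scales are used as in \cite{B,T,Bu}. Logarithmic rates for other equations were obtained by counting scales in \cite{MR,BP,BMT}. The new ingredient is the iteration just described, which replaces induction on energy and concentration compactness.

\subsection*{Outline of the paper}
Section 2 collects preliminary estimates. Proposition \ref{prop} is proved in Section 3, and Theorems \ref{thm1} and \ref{thm2} in Section 4. Section 5 contains the proofs of Corollary \ref{cor} and Proposition \ref{sharp}.

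\section{Preliminaries and Strichartz estimates}

Unless stated otherwise, constants depend only on $d$ and $p$. We write $\|\cdot\|_q$ for the $L^q(\R^d)$ norm. For $N>0$, the multiplier $P_{\le N}$ has symbol $\varphi(\xi/N)$, where $\varphi$ is smooth and radial, $0\le\varphi\le1$, $\varphi=1$ for $|\xi|\le1$ and $\varphi=0$ for $|\xi|\ge2$. We put $P_{>N}=1-P_{\le N}$ and $P_N=P_{\le N}-P_{\le N/2}$. Sums over frequencies are dyadic.

For $f\in\dot H^{s_c}$ and $q\ge2$, Bernstein's inequality gives
\begin{equation}\label{bern}
\|P_{\le N}f\|_q\lesssim_\beta N^\beta\|f\|_{\dot B^\nu}\qquad\text{if }\beta=\tfrac d2-\tfrac dq-\nu>0 .
\end{equation}
For $0\le\kappa\le d/2$ define $r(\kappa)$ by $1/r(\kappa)=1/2+\kappa/d$. The dispersive estimate and Bernstein's inequality give
\begin{equation}\label{disp}
\|e^{it\Delta}P_{\le N}G\|_\infty\lesssim N^{d/2-\kappa}|t|^{-\kappa}\|G\|_{r(\kappa)} .
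\end{equation}
By the Strichartz estimates \cite{KT}, $\|e^{it\Delta}P_Nf\|_{L^q_tL^\infty_x}\lesssim N^{d/2-2/q}\|P_Nf\|_2$ for $2\le q\le\infty$. Real interpolation then yields
\begin{equation}\label{str}
\|e^{it\Delta}f\|_{L^p_tL^\infty_x}\lesssim\|f\|_{\dot H^{s_c}} .
\end{equation}

\begin{lemma}\label{para}
For $f\in\dot H^{s_c}$ and $0\le\kappa\le d/2$,
\[
\|P_NF(f)\|_{r(\kappa)}\lesssim\sum_L\min\{1,(L/N)^k\}\,\|P_{\le2L}f\|_{dp/\kappa}^p\,\|P_Lf\|_2 .
\]
\end{lemma}

\begin{proof}
Since $f\in L^{dp/2}$, we have $F(f)=\sum_LG_L$ in the sense of distributions, where
\[
G_L=F(P_{\le L}f)-F(P_{\le L/2}f)=\int_0^1F'(v_\theta)P_Lf\,d\theta,\qquad v_\theta=P_{\le L/2}f+\theta P_Lf,
\]
and $F'$ is the real differential. For $j\le k$, our assumption on $p$ bounds $\nabla^j[F'(v)]$ by a sum of terms $|v|^{p-m}\prod_{i=1}^m|\nabla^{j_i}v|$ with $m\le p$ and $\sum j_i=j$. H\"older's and Bernstein's inequalities give
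\[
\|G_L\|_{r(\kappa)}+L^{-k}\|\nabla^kG_L\|_{r(\kappa)}\lesssim\|P_{\le2L}f\|_{dp/\kappa}^p\|P_Lf\|_2 .
\]
Finally, $\|P_NG\|_r\lesssim\min\{\|G\|_r,N^{-k}\|\nabla^kG\|_r\}$.
\end{proof}

Taking $\kappa=0$ and using Schur's test, we obtain
\begin{equation}\label{moser}
\|F(f)\|_Z\lesssim_\nu\|f\|_\infty^p\|f\|_Z\qquad\text{for }Z=\dot B^\nu\text{ or }\dot H^\nu,\quad0<\nu<k .
\end{equation}

We use the standard local theory (see \cite{CW,KV}). For $u_0\in\dot H^{s_c}$ there is a unique maximal solution of the Duhamel equation that is continuous in $\dot H^{s_c}$ and lies in $L^p_tL^\infty_x$ on compact time intervals. It coincides with the solution defined using $L^{p(d+2)/2}_{t,x}$. If $u\in L^p([0,T_+);L^\infty)$, then $T_+=\infty$ and $u$ scatters in $\dot H^{s_c}$. By \eqref{moser} and Gronwall's inequality, regularity persists:
\begin{equation}\label{pers}
\|u(t)\|_Z\le\|u(t_0)\|_Z\exp\Big(C_\nu\int_{t_0}^t\|u\|_\infty^p\,dt'\Big).
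\end{equation}
To justify this, first replace the weight $N^\nu$ by $\min\{N^\nu,\Theta N^{s_c}\}$, and then let $\Theta\to\infty$.

\begin{lemma}[Local mass]\label{mass}
Let $v\in C_t\dot H^{s_c}$ solve $iv_t+\Delta v=Vv$, where $V\in L^1_tL^\infty_x$ is complex-valued. Let $K,R\ge1$, $x_0\in\R^d$ and $\phi(x)=\langle(x-x_0)/R\rangle^{-d}$. Then $\mu(t)=\|\phi v(t)\|_2$ satisfies
\[
|\mu'|\lesssim\big(\|\iIm V\|_\infty+K/R\big)\mu+R^{-1}\|\nabla P_{>K}v\|_2 .
\]
\end{lemma}

\begin{proof}
The identity $\partial_t|v|^2=-2\divop\iIm(\bar v\nabla v)+2(\iIm V)|v|^2$ and the bound $|\nabla\phi|\lesssim\phi/R$ give
\[
|\mu'|\lesssim\|\iIm V\|_\infty\,\mu+R^{-1}\|\phi\nabla v\|_2 .
\]
Since $\phi(x)\lesssim\phi(y)\langle K(x-y)\rangle^d$, Young's inequality gives $\|\phi\nabla P_{\le K}v\|_2\lesssim K\mu$.
\end{proof}

\section{Proof of Proposition \ref{prop}}

\subsection{Preliminary construction}

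We assume throughout that $(p+1)\delta\le\alpha/6$. Translate time so that the final time is $0$ and the initial time is $t_-\le0$. Extend $u$ to $t<t_-$ by its free evolution $\ul$. Then
\begin{equation}\label{ext}
iu_t+\Delta u=\chi(t)F(u)\quad\text{on }(-\infty,0],\qquad\chi=\mathbf 1_{[t_-,0]}.
\end{equation}
In Subsections 3.2 and 3.3, $u$ is any such solution with
\begin{equation}\label{apriori}
\sup_{t\le0}\|u(t)\|_{X^\sigma}\le B,\qquad B\ge2 .
\end{equation}
We write $Y_1\lessapprox Y_2$ for $Y_1\le CB^CY_2$, where $C=C(d,p)$ does not depend on $\delta$. For an interval $J\subset(-\infty,0]$ set
\[
D_J(t)=\int_Je^{i(t-t')\Delta}\chi(t')F(u(t'))\,dt' .
\]
Given $T\ge2$, put $\Lambda=T$ if $d=3$, and $\Lambda=2$ if $d\ge4$.

\subsection{High frequencies from the past}

\begin{lemma}\label{past}
If $t\ge\sup J+T/40$, then $\|P_{>\Lambda}D_J(t)\|_\infty\lessapprox T^{-5/6}$.
\end{lemma}

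\begin{proof}
Let $\kappa=3/2$ if $d=3$, and $\kappa=11/6$ if $d\ge4$. By \eqref{bern},
\[
\|P_{\le2L}u\|_{dp/\kappa}^p\lessapprox L^{2+p\delta-\kappa}.
\]
The exponent $2+p\delta-\kappa-\sigma$ lies in $[-d/2,-1/4]$, so Lemma \ref{para} gives
\[
\|P_NF(u)\|_{r(\kappa)}\lessapprox N^{2+p\delta-\kappa-\sigma}.
\]
Apply \eqref{disp} and integrate in time. For $N\ge1$ this gives
\[
\|P_ND_J(t)\|_\infty\lessapprox N^{\alpha+(p+1)\delta+2-2\kappa}T^{1-\kappa}\le N^{-1/3}T^{1-\kappa}.
\]
Summing over $N=2\Lambda,4\Lambda,\dots$ gives $\Lambda^{-1/3}T^{1-\kappa}\le T^{-5/6}$.
\end{proof}

\subsection{Morawetz control}

The next proposition is the step that will be iterated. The thresholds it must beat are $T^{-1/4}$ in $L^2_tL^\infty_x$ and $T^{-3/4}$ in $L^\infty_{t,x}$, and it beats both by a factor $T^{-1/20}$.

\begin{proposition}\label{step}
There is $C_1=C_1(d,p)$ with the following property. Let $T\ge B^{C_1}$, $t_0\in[-T,-T/2]$ and $\theta\in[1/4,2/5]$. Suppose that
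\begin{equation}\label{hyp}
\|P_{\le1}e^{i(t-t_0)\Delta}u(t_0)\|_{L^2([t_0,0];L^\infty)}\le T^{-1/4}.
\end{equation}
Then there is $t_1\in[-\theta T,-\theta T/2]$ such that $D=D_{[t_0,t_1]}$ satisfies
\begin{align}
\|P_{\le2}D\|_{L^2([t_1,0];L^\infty)}&\le T^{-3/10},\label{out1}\\
\|D(t)\|_\infty&\le T^{-4/5}\qquad\text{for }t\ge t_1+T/40.\label{out2}
\end{align}
\end{proposition}

\begin{proof}
Let $I=[t_0,0]$. By taking $C_1$ large, we may bound each of the finitely many factors $CB^C$ below by $T^{1/100}$.

\smallskip
\emph{Step 1: the background solution.}
Let $\ell(t)=P_{\le1}e^{i(t-t_0)\Delta}u(t_0)$. For $|\tau|\le1$, the kernel of $e^{i\tau\Delta}P_{\le2}$ is bounded in $W^{1,1}$. Hence $\|\ell(t)\|_{W^{1,\infty}}\lesssim\|\ell(t')\|_\infty$ whenever $|t-t'|\le1$, and \eqref{hyp} gives
\[
\|\ell\|_{L^q(I;W^{1,\infty})}\le C_*T^{-1/4}\qquad(2\le q\le\infty).
\]
Let $z$ solve \eqref{ext} with $z(t_0)=\ell(t_0)$. Put $Z=\dot B^\sigma\cap\dot B^{d/2+5/4}$, and note that $d/2+5/4<k$. By Bernstein's inequality, $Z$ embeds in $W^{1,\infty}$ and in $L^{7dp/12}$. Also $\|z(t_0)\|_Z\lesssim B$.

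Consider an interval $[t_0,t']$ on which $\|z\|_{L^p_tL^\infty_x}\le2C_*T^{-1/4}$. Since $p\ge4$, \eqref{pers} and \eqref{moser} give
\begin{equation}\label{zb}
\|z\|_{L^\infty_tZ}\lesssim B,\qquad\|F(z)\|_{L^1_tZ}\lesssim BT^{-1}.
\end{equation}
It follows that $\|z-\ell\|_{L^q_tW^{1,\infty}}\lesssim BT^{-1/2}$ there, for $2\le q\le\infty$. By continuity, $z$ exists on all of $I$ and satisfies \eqref{zb} on $I$. Moreover $\zeta(t):=\|z(t)\|_{W^{1,\infty}}$ obeys
\begin{equation}\label{zeta}
\|\zeta\|_{L^2(I)}+\|\zeta\|_{L^\infty(I)}\lesssim T^{-1/4}.
\end{equation}

\smallskip
\emph{Step 2: the mass of the remainder.}
The function $w=u-z$ solves
\[
iw_t+\Delta w=\chi\cN,\qquad\cN=F(z+w)-F(z),\qquad w(t_0)=P_{>1}u(t_0).
\]
By \eqref{apriori} and \eqref{zb},
\begin{equation}\label{wb}
\|w(t_0)\|_2\le B,\qquad\|\nabla P_{>1}w(t)\|_2+\|w(t)\|_{\dot B^\sigma}\lesssim B .
\end{equation}
We have $|\cN|\lesssim(|u|^p+|z|^p)|w|$. Lemma \ref{mass}, with $K=1$ and $R\to\infty$, therefore shows that $w\in L^\infty(I;L^2)$. Consequently $\cN\in L^1(I;H^1)$ and $w\in C(I;H^1)$. This regularity justifies the identities below by mollification. Set
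\[
g(t)=\|w(t)\|_{p+1}^{p+1},\qquad e(t)=\zeta(t)g(t)+\zeta(t)^p\|w(t)\|_2^2 .
\]
The function $g$ is bounded on $I$, since $2\le p+1\le dp/2$.

Define
\[
W=\frac{|z+w|^{p+2}-|z|^{p+2}}{p+2}-\iRe(F(z)\bar w).
\]
Taylor's formula, applied separately where $|w|\le|z|$ and where $|w|>|z|$, gives
\begin{equation}\label{tay1}
|\iIm(\cN\bar w)|+\Big|\iRe(\cN\bar w)-2W-\frac p{p+2}|w|^{p+2}\Big|\lesssim|z||w|^{p+1}+|z|^p|w|^2 .
\end{equation}
As a function of $(z,w)\in\R^2\times\R^2$, $W$ has gradient $\cN$ in $w$ and gradient $\cN-F'(z)w$ in $z$. Thus
\begin{equation}\label{tay2}
|\nabla W-\iRe(\bar\cN\nabla w)|\lesssim\big(|w|^{p+1}+|z|^{p-1}|w|^2\big)|\nabla z| .
\end{equation}
The right sides of \eqref{tay1} and \eqref{tay2} have spatial integral $O(e(t))$. In particular, $\frac d{dt}\|w\|_2^2\lesssim e$.

Now let $J=[t_0,t']\subset I$ be any interval with
\begin{equation}\label{boot}
\|g\|_{L^2(J)}\le T^{1/4}.
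\end{equation}
By \eqref{zeta}, $\int_J\zeta g\lesssim1$ and $\int_J\zeta^p\lesssim T^{-1}$. Gronwall's inequality and \eqref{wb} give
\begin{equation}\label{H1}
\|w\|_{L^\infty(J;H^1)}\lesssim B,\qquad\int_Je\,dt\lesssim1 .
\end{equation}

\smallskip
\emph{Step 3: the interaction Morawetz estimate on $J$.}
Fix $N\ge1$. Following \cite{TVZ}, take the convex weight $a(x)=(|x|^2+N^{-2})^{1/2}$. It satisfies $|\nabla a|\le1$ and $0\le\Delta a\lesssim|x|^{-1}$. Since
\[
-\Delta^2\langle x\rangle=(d-1)(d-3)\langle x\rangle^{-3}+6(d-3)\langle x\rangle^{-5}+15\langle x\rangle^{-7},
\]
we also have $-\Delta^2a\ge15N^3\langle Nx\rangle^{-7}$.

Put $\rho=|w|^2$, $j=2\iIm(\bar w\nabla w)$ and $\Phi=\nabla a*\rho$. The local laws for mass and momentum are
\begin{align*}
\partial_t\rho&=-\divop j+2\chi\iIm(\cN\bar w),\\
\partial_tj_m&=\partial_m\Delta\rho-4\partial_n\iRe(\partial_m\bar w\,\partial_nw)+2\chi\iRe(\bar\cN\partial_mw-\bar w\,\partial_m\cN),
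\end{align*}
with repeated indices summed. They give
\begin{align*}
\frac d{dt}\int\Phi\cdot j\,dx={}&\iint(-\Delta^2a)(x-y)\rho(x)\rho(y)\,dx\,dy\\
&+\iint\partial_m\partial_na(x-y)\big[4\rho(y)\iRe(\partial_m\bar w\,\partial_nw)(x)-j_m(x)j_n(y)\big]\,dx\,dy\\
&+2\chi\int\big[2\Phi\cdot\iRe(\bar\cN\nabla w)+(\divop\Phi)\iRe(\cN\bar w)\big]\,dx\\
&+2\chi\iint\iIm(\cN\bar w)(y)\,\nabla a(x-y)\cdot j(x)\,dx\,dy .
\end{align*}
The second line is nonnegative, by convexity of $a$, symmetrization in $x$ and $y$, and the Cauchy--Schwarz inequality. By \eqref{H1} and Hardy's inequality,
\[
\|j\|_1+\|\Phi\|_\infty+\|\divop\Phi\|_\infty\lesssim B^2 .
\]
The fourth line is therefore $O(B^2e)$. By \eqref{tay2} and an integration by parts, the third line equals
\[
2\chi\int(\divop\Phi)\big(\iRe(\cN\bar w)-2W\big)\,dx+O(B^2e).
\]
This is at least $-CB^2e$, by \eqref{tay1} and $\divop\Phi\ge0$. Integrating over $J$ and using \eqref{H1}, we find
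\[
N^3\int_J\sup_{x_0}\|w(t)\|_{L^2(|x-x_0|\le1/N)}^4\,dt\lesssim B^4 .
\]
The kernel of $P_{\le N}$ decays rapidly, so $\|P_{\le N}w\|_\infty\lesssim N^{d/2}\sup_{x_0}\|w\|_{L^2(|x-x_0|\le1/N)}$. We conclude that
\begin{equation}\label{mor}
\|P_{\le N}w\|_{L^4(J;L^\infty)}^4\lesssim B^4N^{2d-3}\qquad(N\ge1).
\end{equation}

\smallskip
\emph{Step 4: the nonlinearity is a weak source.}
Let $w_1=P_{\le1}w$, and $w_N=P_Nw$ for dyadic $N\ge2$. On $J$ we have $\|w_N\|_2\lesssim BN^{-\sigma}$ and $\|w_N\|_\infty\lesssim BN^{\alpha+\delta}$. Put
\[
g_N=\|w_N\|_{p+1}^{p+1}\le\|w_N\|_2^2\|w_N\|_\infty^{p-1}.
\]
We estimate $g_N$ first by these bounds alone, and then using \eqref{mor} for two of the factors $\|w_N\|_\infty$:
\[
\|g_N\|_{L^2(J)}\lessapprox T^{1/2}N^{2+\alpha-d+(p+1)\delta},\qquad
\|g_N\|_{L^2(J)}\lessapprox N^{1/2-\alpha+(p-1)\delta}.
\]
The geometric mean with weights $1/3$ and $2/3$ gives
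\[
\|g_N\|_{L^2(J)}\lessapprox T^{1/6}N^{(3-d-\alpha)/3+(p+1)\delta}\le T^{1/6}N^{-\alpha/6}.
\]
By the triangle inequality in $L^{2(p+1)}_tL^{p+1}_x$, it follows that $\|g\|_{L^2(J)}\lessapprox T^{1/6}$. This strictly improves \eqref{boot}. By continuity, this bound and \eqref{H1} hold with $J=I$.

Let $Y=L^1+L^{r(3/2)}$. Since $|\cN|\lesssim|w|^{p+1}+|z|^p|w|$, we have
\[
\|\cN\|_Y\lesssim g+\|z\|_{2dp/3}^p\|w\|_2 .
\]
Interpolation and \eqref{zb} give
\[
\|z\|_{2dp/3}^p\le\|z\|_\infty^{p/8}\|z\|_{7dp/12}^{7p/8}\lessapprox\zeta^{1/2}.
\]
Also $\|\zeta^{1/2}\|_{L^2(I)}\lesssim T^{1/8}$ by \eqref{zeta}. Hence $h=(g+\zeta^{1/2})\mathbf 1_I$ satisfies
\begin{equation}\label{source}
\|\cN(t)\|_Y\lessapprox h(t)\quad(t\in I),\qquad\|h\|_{L^2}\lessapprox T^{1/6}.
\end{equation}

\smallskip
\emph{Step 5: the emitted wave.}
By \eqref{source} and the Hardy--Littlewood maximal theorem in $L^2$, there is $t_1\in[-\theta T,-\theta T/2]$ with
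\[
\sup_{\tau>0}\frac1\tau\int_{t_1-\tau}^{t_1}h\,dt'\lessapprox T^{-1/3}.
\]
For $t\ge t_1$ the kernel $\langle t-t'\rangle^{-3/2}$ is monotone on $t'\le t_1$, so
\begin{equation}\label{conv}
\int_{t_0}^{t_1}\langle t-t'\rangle^{-3/2}h(t')\,dt'\lessapprox T^{-1/3}\langle t-t_1\rangle^{-1/2}.
\end{equation}
Split $D=D'+D''$ according to $F(u)=\cN+F(z)$. By \eqref{zb}, $\|D''(t)\|_\infty\lessapprox T^{-1}$ for all $t$. By \eqref{disp} and Bernstein's inequality,
\[
\|e^{i\tau\Delta}P_{\le2}G\|_\infty\lesssim\langle\tau\rangle^{-3/2}\|G\|_Y .
\]
Thus \eqref{conv} gives
\[
\|P_{\le2}D\|_{L^2([t_1,0];L^\infty)}\lessapprox T^{-1/3}(\log T)^{1/2}+T^{-1/2},
\]
which proves \eqref{out1}.

We also have $\|e^{i\tau\Delta}P_{\le\Lambda}G\|_\infty\lesssim|\tau|^{-3/2}\|G\|_Y$. Indeed, if $d\ge4$ then $\Lambda=2$, and if $d=3$ then $Y=L^1$. For $t\ge t_1+T/40$, \eqref{conv} therefore gives $\|P_{\le\Lambda}D(t)\|_\infty\lessapprox T^{-5/6}$. Lemma \ref{past} gives the same bound for $P_{>\Lambda}D(t)$. This proves \eqref{out2}.
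\end{proof}

\subsection{The first scale}

We now turn to the hypotheses of Proposition \ref{prop}. Enlarge $C_1$ if necessary, and set
\[
T=B^{C_1},\qquad K=T^{d/2+2},\qquad R=KT,\qquad\delta_*=\min\Big\{\frac\alpha{6(p+1)},\frac{4\alpha}{3C_1}\Big\}.
\]
The statement is scale invariant, so we may assume $N=K$. Then \eqref{apriori} holds and $t_*\in[-1,0]$. If $C_0$ is large enough,
\begin{equation}\label{small}
\|P_{\le K}u(t_*)\|_\infty+\cA(0)\le B^{-C_0}K^\alpha\le T^{-1}(RT)^{-d/2}.
\end{equation}
It suffices to prove that $\|u(0)\|_\infty\le1$.

Let $t_0=-T$ and $U_0(t)=e^{i(t-t_0)\Delta}u(t_0)$. Apply Lemma \ref{mass} to $u$, backwards from $t_*$ to $t_0$, and then to $U_0$, forwards from $t_0$. In both cases $V$ is real, so $|\mu'|\lesssim T^{-1}(\mu+B/K)$. For $t\in[-T,0]$ we obtain
\[
\|\phi U_0(t)\|_2\lesssim\|\phi u(t_*)\|_2+B/K\lesssim R^{d/2}\|P_{\le K}u(t_*)\|_\infty+B/K .
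\]
By the Cauchy--Schwarz inequality, $|P_{\le\Lambda}U_0(t,x_0)|\lesssim\Lambda^{d/2}\|\phi U_0(t)\|_2$. Since $x_0$ is arbitrary and $\Lambda,B\le T$, \eqref{small} gives
\begin{equation}\label{low0}
\|P_{\le\Lambda}U_0(t)\|_\infty\lesssim T^{-1}\qquad(-T\le t\le0).
\end{equation}
For the high frequencies we use $U_0=\ul-iD_{(-\infty,t_0]}$ and Lemma \ref{past}. Altogether,
\begin{equation}\label{all0}
\|U_0(t)\|_\infty\lesssim\|\ul(t)\|_\infty+T^{-4/5}\qquad(-T/2\le t\le0).
\end{equation}

\subsection{Recursive control and conclusion of the argument}

Put $A=T^{-3/4}$ and $\theta=2^{4\alpha/3-2}\in[1/4,2/5]$. For $j\ge0$ set
\[
\lambda_j=2^j,\qquad T_j=\lambda_j^{4\alpha/3}T,\qquad\tau_j=\lambda_j^{-2}T_j=\theta^jT .
\]
Then $A=\lambda_j^\alpha T_j^{-3/4}$ for every $j$. We construct times $t_j\in[-\tau_j,-\tau_j/2]$ such that $U_j(t)=e^{i(t-t_j)\Delta}u(t_j)$ satisfies
\begin{equation}\label{ind}
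\|P_{\le\lambda_j}U_j\|_{L^2([t_j,0];L^\infty)}\le A\tau_j^{1/2}.
\end{equation}
For $j=0$ this follows from \eqref{low0}.

Suppose that \eqref{ind} holds for the indices $0,\dots,j$. The rescaled solution $\lambda_j^{-\alpha}u(\lambda_j^{-2}t,\lambda_j^{-1}x)$ satisfies \eqref{apriori} with $\lambda_j^\delta B$ in place of $B$. By the choice of $\delta_*$, we have $T_j\ge(\lambda_j^\delta B)^{C_1}$. After rescaling, \eqref{ind} is exactly \eqref{hyp} with $T_j$ in place of $T$. Proposition \ref{step} therefore gives $t_{j+1}\in[-\tau_{j+1},-\tau_{j+1}/2]$ such that $D_j=D_{[t_j,t_{j+1}]}$ satisfies
\begin{align}
\|P_{\le\lambda_{j+1}}D_j\|_{L^2([t_{j+1},0];L^\infty)}&\le T_j^{-1/20}A\tau_j^{1/2},\label{Dj1}\\
\|D_j(t)\|_\infty&\le T_j^{-1/20}A\qquad\text{for }t\ge-\tau_{j+2}.\label{Dj2}
\end{align}
For the range of times in \eqref{Dj2} we used
\[
-\tau_{j+2}-t_{j+1}\ge(\tfrac12-\theta)\theta\tau_j\ge\tau_j/40 .
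\]

Now $U_{j+1}=U_0-i\sum_{m=0}^jD_m$. On $[t_{j+1},0]$ we apply \eqref{all0} to $U_0$, \eqref{Dj2} to $D_m$ for $m<j$, and \eqref{Dj1} to $D_j$. The numbers $T_m$ grow geometrically, and $\cA(0)\le T^{-1}$. Hence
\begin{align*}
\|P_{\le\lambda_{j+1}}U_{j+1}\|_{L^2([t_{j+1},0];L^\infty)}&\lesssim\tau_{j+1}^{1/2}\Big(\cA(0)+A\sum_{m\ge0}T_m^{-1/20}\Big)\\
&\lesssim T^{-1/20}A\tau_{j+1}^{1/2}.
\end{align*}
The implicit constant does not depend on $j$. For $C_1$ large this proves \eqref{ind} for $j+1$, and closes the induction.

The $L^\infty$ norm is lower semicontinuous under convergence in $\dot H^{s_c}$. In particular, $\|\ul(0)\|_\infty\le\cA(0)$. So \eqref{all0} and \eqref{Dj2} give $\|U_j(0)\|_\infty\lesssim T^{-4/5}$, uniformly in $j$. Since $t_j\to0$, we have $U_j(0)\to u(0)$ in $\dot H^{s_c}$. Therefore $\|u(0)\|_\infty\le CT^{-4/5}\le1$. This proves Proposition \ref{prop}. \qed

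\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

We return to the original time variable. For $0\le\delta\le1$, Bernstein's inequality and Young's inequality for sequences give
\begin{equation}\label{count}
\sum_NN^{-2(\alpha+\delta)}\|P_{\le N}f\|_\infty^2\lesssim\|f\|_{\dot H^{s_c-\delta}}^2 .
\end{equation}

\begin{lemma}\label{point}
There is $C_2=C_2(d,p)$ with the following property. Suppose that $\sup_{0\le t'\le t}\|u(t')\|_{\dot H^{s_c-\delta}}\le E$, where $E\ge2$. Assume that either $\delta=0$, or else $s_c>1$, $0<\delta\le E^{-C_2}$ and $\cA(t)\le E$. Then
\[
\|u(t)\|_\infty\le\exp(E^{C_2})\,\cA(t).
\]
\end{lemma}

\begin{proof}
For $C_2$ large we have $\delta\le\delta_*$ and $s_c-\delta\ge1$. We may assume $0<\cA(t)<\infty$. Put $B=2E$ and $\varepsilon=B^{-C_0}$, and let $N_1$ be the least dyadic number with $\varepsilon N_1^\alpha\ge2\cA(t)$. By \eqref{count} and the pigeonhole principle, there is a dyadic $N$ with
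\[
N_1\le N\le2^{C\varepsilon^{-2}E^2}N_1,\qquad\|P_{\le N}u(t)\|_\infty\le\tfrac14\varepsilon N^{\alpha+\delta}.
\]
We have $N^\delta\le2$. This is trivial if $\delta=0$. Otherwise it follows from $\log_2N\le E^C$, once $C_2$ is large. Proposition \ref{prop} therefore applies with $t_*=t$, and gives
\[
\|u(t)\|_\infty\le N^\alpha\le\exp(E^{C_2})\cA(t).\qedhere
\]
\end{proof}

Since $p>2$, the maximal theorem and \eqref{str} give
\begin{equation}\label{maxi}
\|\cA\|_{L^p(\R)}\lesssim\|u_0\|_{\dot H^{s_c}} .
\end{equation}
H\"older's inequality gives
\begin{equation}\label{hold}
\|u\|_S^{p(d+2)/2}\le\|u\|_{L^p_tL^\infty_x}^p\|u\|_{L^\infty_tL^{dp/2}_x}^{dp/2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm2}]
The pointwise bound is Lemma \ref{point} with $\delta=0$. By \eqref{maxi}, it implies $\|u\|_{L^p([0,T_+);L^\infty)}\le\exp(E^C)$. Hence $T_+=\infty$ and $u$ scatters. The bound for $\|u\|_S$ follows from \eqref{hold} and the embedding $\dot H^{s_c}\subset L^{dp/2}$.
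\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Rescale with $\lambda=1/M$. The new solution, still denoted by $u$, satisfies
\[
\|u_0\|_{\dot H^{s_c+1}}\le1,\qquad\sup_t\|u(t)\|_{\dot H^{s_c-\delta}}\le\cE .
\]
Interpolation gives $\|u_0\|_{\dot H^{s_c}}\le\cE$. Since $s_c<d/2<s_c+1$, it also gives $\cA(t)\le\|\ul\|_{L^\infty_{t,x}}\lesssim\cE$.

If the constant in the theorem is large, Lemma \ref{point} applies at every $t<T_+$, with a fixed multiple of $\cE$ in place of $E$. Together with \eqref{maxi}, it yields
\[
\|u\|_{L^p_tL^\infty_x}+\|u\|_{L^\infty_{t,x}}\le\exp(\cE^{C'})\qquad\text{on }[0,T_+).
\]
So $T_+=\infty$ and $u$ scatters. We have $\dot H^{s_c-\delta}\subset L^q$ with $q=d/(\alpha+\delta)\le dp/2$. Interpolating with $L^\infty$ bounds $u$ in $L^\infty_tL^{dp/2}_x$, and \eqref{hold} then gives $\|u\|_S\le\exp(\cE^C)$. Undoing the scaling multiplies the $L^\infty_{t,x}$ norm by $M^\alpha$.
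\end{proof}

\section{Proof of Corollary \ref{cor} and Proposition \ref{sharp}: rates of growth}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $m=\|\ul\|_{L^\infty_{t,x}}$. This is finite, and $\cA\le m$.

(a) The function $E(t)=\sup_{0\le t'\le t}\|u(t')\|_{\dot H^{s_c}}$ is continuous, and it tends to infinity as $t\nearrow T_+$ by Theorem \ref{thm2}. Given $t$ with $E(t)\ge2$, choose $t_1\in(t,T_+)$ with $E(t_1)=2E(t)$. By \eqref{pers} and Lemma \ref{point},
\[
1\lesssim\int_t^{t_1}\|u\|_\infty^p\,dt'\le(T_+-t)\,m^p\exp\big(p(2E(t))^{C_2}\big).
\]
Taking logarithms proves (a).

(b) We have $\sup_t\|u(t)\|_{X^{s_c}}\le CB$. Put $\varepsilon=(CB)^{-C_0}$, and fix a dyadic $N_1\ge1$ with $\varepsilon N_1^\alpha\ge2m$. We claim that, for every $t_*\in[0,T_+)$,
\[
\|P_{\le N}u(t_*)\|_\infty>\tfrac12\varepsilon N^\alpha\qquad\text{whenever }N_1\le N\le(T_+-t_*)^{-1/2}.
\]
Otherwise Proposition \ref{prop}, with $\delta=0$, gives $\|u(t)\|_\infty\le N^\alpha$ for all $t\in[t_*,T_+)$. Then $u\in L^p([0,T_+);L^\infty)$, which contradicts $T_+<\infty$.

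By the claim and \eqref{count}, for $0\le\delta\le1$,
\[
\|u(t)\|_{\dot H^{s_c-\delta}}^2\gtrsim\varepsilon^2\sum_{N_1\le N\le(T_+-t)^{-1/2}}N^{-2\delta}.
\]
For $\delta=0$ this is the first bound. For $\delta>0$ with $N_1^\delta\le2$, letting $t\nearrow T_+$ gives the second.
\end{proof}

\begin{proof}[Proof of Proposition \ref{sharp}]
Here constants may depend on $u$. We use the following facts from \cite[Theorem 1.1 and \S1.2]{BCGS}. The solution has data in $C^\infty_c$, lies in $C([0,T_+);H^n)$ for every $n$, and blows up at $T_+<\infty$. In self-similar variables it converges, up to a phase, to a profile in $\dot H^{s_c+\gamma}$, for some $0<\gamma<\alpha$. In particular,
\begin{equation}\label{typeI}
\|u(t)\|_{\dot H^{s_c+\gamma}}\lesssim(T_+-t)^{-\gamma/2}.
\end{equation}

Put $\beta=p\gamma/2\in(0,1)$ and $\kappa=1-\beta$. By \eqref{bern} and \eqref{typeI},
\[
\|P_{\le2L}u(t)\|_{dp/\kappa}^p\lesssim L^{1-\beta}(T_+-t)^{-\beta}.
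\]
Lemma \ref{para}, followed by Bernstein's inequality from $L^{r(\kappa)}$ to $L^2$, gives
\begin{equation}\label{force}
N^{s_c}\|P_NF(u(t))\|_2\lesssim N^{2-2\beta}(T_+-t)^{-\beta}\|u(t)\|_{\dot B^{s_c}} .
\end{equation}

Let $\eta>0$ and $b(t)=\sup_{0\le t'\le t}\|u(t')\|_{\dot B^{s_c}}$, which is finite for $t<T_+$. When $T_+-t\ge\eta N^{-2}$, \eqref{typeI} gives $N^{s_c}\|P_Nu(t)\|_2\lesssim\eta^{-\gamma/2}$. For later times we use Duhamel's formula and \eqref{force}, starting from $\max\{0,T_+-\eta N^{-2}\}$. This gives
\[
b(t)\le b(0)+C\eta^{-\gamma/2}+C\eta^{1-\beta}b(t).
\]
Choosing $\eta$ small shows that $b$ is bounded on $[0,T_+)$.

Conservation of mass controls the frequencies $N\le1$. Hence
\[
\|u(t)\|_{\dot H^{s_c-\delta}}^2\lesssim1+\sum_{N\ge1}N^{-2\delta}\lesssim\delta^{-1}.
\]
For the critical norm, use the bound on $b$ when $1\le N\le(T_+-t)^{-1/2}$, and \eqref{typeI} for larger $N$. This gives $\|u(t)\|_{\dot H^{s_c}}^2\lesssim1+|\log(T_+-t)|$.
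\end{proof}

\end{document}
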